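# Tracy–Widom fluctuations for the travel cost of the simple random walk on planar percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Large deviations of the simple random walk on a supercritical percolation cluster are governed by the Lyapunov exponent, which is the first-order growth rate of the cost of traveling under killing at rate $\lambda$. We determine the second order in the plane. For every $p\in(1/2,1)$ and every sufficiently small fixed $\lambda>0$, the cost of traveling a distance $n$ in any direction has GUE Tracy–Widom fluctuations of order $n^{1/3}$. Moreover, the unit sphere of the Lyapunov exponent is $C^2$ with positive curvature. We first prove that the directed landscape is stable: a local model which is close to it on one range of scales comes closer on all larger scales. We then verify the hypothesis by quantitative homogenization.

## 1. Introduction

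### 1.1. The model

Let $\omega$ be Bernoulli bond percolation on $\mathbb Z^2$ with parameter $p\in(1/2,1)$, and let $\mathcal C$ be its infinite cluster. For $x\in\mathbb R^2$, write $[x]$ for a point of $\mathcal C$ closest to the integer part of $x$, ties being broken by a fixed rule. Under $P^x_\omega$, let $(X_j)$ be the simple random walk on $\mathcal C$ started at $[x]$, and let $H(y)$ be the hitting time of $[y]$. For $\lambda>0$, the *travel cost* is
$$a_\lambda(x,y):=-\log E^x_\omega\big[e^{-\lambda H(y)}\big].$$

**Proposition 1.1** (Kubota [K1, K2]). *There is a norm $\alpha_\lambda$, the Lyapunov exponent, such that almost surely $a_\lambda(0,x)=\alpha_\lambda(x)+o(|x|)$. For $x\in\mathbb Z^2$ we have $\alpha_\lambda(x)\le\mathbb E a_\lambda(0,x)$, and each moment of $a_\lambda(0,x)$ grows at most polynomially in $|x|$. The quenched rate function of $X_n/n$ is $\sup_{\lambda}(\alpha_\lambda-\lambda)$.*

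### 1.2. Main results

By symmetry it suffices to consider unit vectors $v$ with $v_1\ge|v_2|$, which we call *directions*.

**Theorem 1.2.** *For every $p\in(1/2,1)$ there is $\lambda_0>0$ with the following property. Let $0<\lambda\le\lambda_0$ and let $v$ be a direction. There are $\chi,\chi'\in(0,\infty)$ such that, with $x_n(y):=nv+\chi' n^{2/3}y\,e_2$, the process*
$$y\longmapsto \frac{\alpha_\lambda(x_n(y))-a_\lambda(0,x_n(y))}{\chi\, n^{1/3}}$$
*converges in finite-dimensional distributions to the Airy$_2$ process as $n\to\infty$. In particular, its value at $y=0$ converges to the GUE Tracy–Widom law, and its mean and variance converge too. As $\lambda\to0$, the ratio $\chi/\lambda^{5/6}$ has a positive finite limit.*

**Theorem 1.3.** *For the same $p$ and $\lambda$, the norm $\alpha_\lambda$ is $C^2$ on $\mathbb R^2\setminus\{0\}$, and its unit sphere has strictly positive curvature everywhere.*

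**Remark 1.4.** Both $p$ and $\lambda$ stay fixed as $n\to\infty$, so Theorem 1.2 concerns the true large deviation regime. It shows that the standard deviation and the non-random fluctuation $\mathbb Ea_\lambda(0,nv)-\alpha_\lambda(nv)$ are both of exact order $n^{1/3}$. We do not treat large $\lambda$, nor the transition probability at a fixed time.

Planar models of this kind are expected to belong to the Kardar–Parisi–Zhang (KPZ) class; see [GRSZ] for the conjecture for random walks in random environments. Tracy–Widom limits are known for solvable models such as the KPZ equation [ACQ] and the Beta walk [BC]. For non-solvable models, KPZ behavior has been obtained by letting a parameter degenerate with the distance. This parameter is the disorder in [AKQ, KQ], the angle to an axis in [GRSZ], and the velocity in [BL, DDP]. Our model is undirected, not elliptic and not solvable, and no parameter degenerates.

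As for the shape, [K2] proves that $\alpha_\lambda$ is continuous in $p$. Differentiability was recently obtained for some planar first- and last-passage models [O, JRS], and [O] also proves strict convexity for exponential weights. Theorem 1.3 gives the stronger property of positive curvature in the present model.

The proof has two parts.

1. For small $\lambda$, the Green function is close to the solution of the stochastic heat equation up to distances slightly beyond $\lambda^{-5/2}$. This is an intermediate disorder limit in the spirit of [AKQ]. The noise is identified by a martingale similar to the one used for effective conductances in [BSW].
2. Closeness to the directed landscape improves with the scale. We replace slabs of the model one at a time by slabs of the landscape; such Lindeberg schemes appear in [KQ, DZ2]. A replacement matters only near the maximum of the sum of the two adjacent height profiles. There the profiles are Brownian to high precision, so the replacement acts through only four moments. These are absorbed by the four parameters of the landscape.

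### 1.3. Organization of the paper

Section 2 collects known estimates. Section 3 proves the stability of the directed landscape and does not involve percolation. Section 4 compares the Green function with the stochastic heat equation. Section 5 combines the two.

Constants $c,C$ may change from line to line. Each argument has a large parameter, namely $n$, $t$ or $1/\epsilon$. A quantity is *negligible* if it is smaller than every negative power of that parameter. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Such events may be intersected over regions of polynomial size. Our random variables have polynomially bounded moments or are truncated, so we omit negligible terms from estimates.

## 2. Preliminaries

### 2.1. Some estimates for percolation

Let $\Delta_\omega u(x)=\sum_{y\sim x}\omega_{xy}(u(y)-u(x))$, let $\mathsf p_t$ be the kernel of $e^{t\Delta_\omega}$, and put $\varrho=\mathbb P(0\in\mathcal C)$. Write $\|u\|_{z,r}$ for the root mean square of $u$ on $\mathcal C\cap B(z,r)$.

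**Proposition 2.1.** *There are $\mathsf a>0$ and random scales $\mathcal X_z$ with $\mathbb P(\mathcal X_z>r)\le Ce^{-r^c}$ such that the following hold.*

1. *(See [K2, Proposition 2.1].) The ball $B(z,\mathcal X_z)$ meets $\mathcal C$. If the cluster of $z$ is finite, its diameter is at most $\mathcal X_z$. The chemical distance between $z,y\in\mathcal C$ is at most $C(|z-y|\vee\mathcal X_z)$.*
2. *([AD, Theorem 2].) There is a harmonic function $\psi$ on $\mathcal C$, linear in $v$ and with stationary increments, such that for $r\ge\mathcal X_z$ the function $\psi(x)-v\cdot x$ is within $Cr^{1-c}$ of a constant in $\|\cdot\|_{z,r}$. If $u$ is harmonic on $\mathcal C\cap B(z,r)$ and $\mathcal X_z\le r'\le r/2$, then $u$ is within $C(r'/r)\|u\|_{z,r}$ of a constant in $\|\cdot\|_{z,r'}$.*
3. *([DG, Theorem 1].) For $y,z\in\mathcal C$ and $t\ge\mathcal X_z\vee|y-z|$,*
$$\Big|\mathsf p_t(z,y)-\frac{e^{-\varrho|y-z|^2/4\mathsf at}}{4\pi\mathsf at}\Big|\le Ct^{-5/4}e^{-|y-z|^2/Ct}.$$

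### 2.2. The stochastic heat equation and the directed landscape

Let $Z(x,s;y,t)$ be the fundamental solution of $\partial_tZ=\frac12\partial_y^2Z+Z\xi$, where $\xi$ is space-time white noise. Put
$$\mathcal Z^T_t(x,y)=T^{-1/3}\big(\log Z(T^{2/3}x,0;T^{2/3}y,Tt)+Tt/24\big).$$
Let $\mathcal L_t(x,y)=\mathcal L(x,0;y,t)$ be the directed landscape [DOV]. It has the law of $t^{1/3}\mathcal L_1(t^{-2/3}x,t^{-2/3}y)$, and $\mathcal L_1(0,y)+y^2$ is the Airy$_2$ process.

**Proposition 2.2.**

1. *([W].) As $T\to\infty$, $\mathcal Z_t^T$ converges in law, locally uniformly, to $2^{-1/2}\mathcal L_{\sqrt2\,t}$.*
2. *([CG], [CGH] and chaining.) The Hölder-$\frac13$ norm of $\mathcal Z_1^T(x,y)+(y-x)^2/2$ on a unit square has a stretched exponential tail, uniformly in the square and in $T\ge1$. The analogous bound holds for $\mathcal L_1$.*
3. *([AJRS].) $Z$ satisfies the Chapman–Kolmogorov equation. Its ratio to the heat kernel is invariant in law under shears, and the local Hölder norms of this ratio have all moments.*

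**Lemma 2.3.** *Uniformly in $T\ge1$, with probability $1-O(R^{-A})$ for every $A$, the values $\mathcal Z^T_1(x,y)$ for $|x|\le1$ and $|y-x|\le R^3$ are within $CT^{-1/3}$ of functions of the noise in the strip of rescaled half-width $R^4/3$ around $x$.*

*Proof.* Apply Proposition 2.2(2) to all dyadic subintervals of $[0,T]$ down to length of order one, with threshold $R(1+j)^C$ in generation $j$. Consider the Chapman–Kolmogorov integral over these times. By a union bound and the parabolic decay, at least half of it comes from paths whose midpoints in generation $j$ deviate from their chords by at most $R(1+j)^C2^{-2j/3}$. These paths stay in the middle half of the strip. In each factor of duration of order one, switching off the noise outside the strip has a Gaussian-small effect, by the chaos expansion. ∎

Letting $T\to\infty$ shows that $\mathcal L_1$ has the same finite range of dependence, up to an arbitrarily small error.

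We also need the description of $\mathcal L_1$ by line ensembles. In the next proposition and in Section 3, Brownian motions have variance 2.

**Proposition 2.4** ([DOV, DZ1, SV]). *For $x\le x'$, let $\Gamma(x,x';y)\ge0$ be $\mathcal L_1(x,y)+\mathcal L_1(x',y)$ minus the weight of the best pair of disjoint paths from $x,x'$ to $y$. It decreases when $[x,x']$ is enlarged. For each root $x_0$ there is a parabolic Airy line ensemble $\mathcal A$ centered at $x_0$ with the following properties.*

1. *$\mathcal A_1=\mathcal L_1(x_0,\cdot)$ and $\mathcal A_1-\mathcal A_2=\Gamma(x_0,x_0;\cdot)$.*
2. *For $x>x_0$ there are functions $h_j^x$ with $h_1^x=\mathcal L_1(x,\cdot)$, $h^x_1-h^x_2=\Gamma(x_0,x;\cdot)$ and*
$$h_j^x(y)=\sup_{z\le y}\big(h^x_{j+1}(z)+\mathcal A_j(y)-\mathcal A_j(z)\big).\tag{2.1}$$
*For every bounded interval $J$, the function $h^x_{j+1}$ is determined by $\mathcal A$ outside $\{1,\dots,j\}\times J$. The mirror image of this statement holds for $x<x_0$, with the same $\mathcal A$.*
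3. *([CH].) Given everything else, $\mathcal A_1|_J$ is a Brownian bridge conditioned to stay above $\mathcal A_2$.*
4. *([D].) If $|J|\le3$, the law of $\mathcal A$ is at most $C_k$ times a law under which, given everything else, the top $k$ lines on $J$ are independent Brownian bridges.*

## 3. Stability of the directed landscape

### 3.1. The contraction and its iteration

A *kernel* is a random function $\mathcal K:\mathbb R^2\to[-\infty,\infty)$. Products are max-plus products of independent kernels: $\mathcal K\mathcal K'(x,y)=\sup_z(\mathcal K(x,z)+\mathcal K'(z,y))$. *Data* are functions $f,g$ which are bounded above and equal $-\infty$ outside their nonempty supports. Set
$$\langle f,\mathcal K,g\rangle=\sup_{x,y}\big(f(x)+\mathcal K(x,y)+g(y)\big),$$
$$\|\mathcal K-\mathcal K'\|_w=\sup\big|\mathbb EF(\langle f,\mathcal K,g\rangle)-\mathbb EF(\langle f,\mathcal K',g\rangle)\big|,$$
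where $F$ is 1-Lipschitz and $f,g$ are supported in $[-w,w]$. Given $R$, a kernel is *local* if:

* **(L1)** its law is translation invariant, and rows indexed by sets at distance at least $R^4$ are independent;
* **(L2)** $\mathcal K\le R$, $\mathcal K(x,x)\ge-R$, and $\mathcal K(x,y)=-\infty$ for $|x-y|>R^3$.

Constant factors in these ranges are immaterial.

Let $\Xi_t(\mathcal K)\in\mathbb R^4$ consist of the means of $\mathcal K(0,jt^{2/3})$, $j=-1,0,1$, and the mean absolute deviation of $\mathcal K(0,0)$. Consider the family
$$\mathcal L^\theta_t(x,y)=\theta_1t+\theta_2(y-x)+\theta_3\mathcal L_{\theta_4t}(x,y),$$
and put $|\theta|_t=|\theta_1|t^{2/3}+|\theta_2|t^{1/3}+|\theta_3|+|\theta_4|$. The vector $\Xi_t(\mathcal L_t^\theta)$ records the location, the slope $\theta_2$, the curvature $\theta_3/\theta_4$ and the amplitude $\theta_3\theta_4^{1/3}$. Hence $\theta\mapsto t^{-1/3}\Xi_t(\mathcal L_t^\theta)$ is smooth and bi-Lipschitz for $|\cdot|_t$ when $\theta_3,\theta_4\in[1/8,8]$.

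**Theorem 3.1.** *There are absolute constants $c,\iota_0,C_0>0$ with the following property. Fix $A$, let $n$ be a large power of two, and let $n^{1/A}\le R\le n^{\iota_0}$ and $n^{-A}\le\delta\le n^{-C_0}$. Let $\mathcal M_k$ be the $k$-fold product of a local kernel. Assume:*

* **(A1)** *w.o.p., for $k\le n$, $|x|\le1$ and $|y-x|\le R^3k$,*
$$|\mathcal M_k(x,y)+(y-x)^2/k|\le Rk^{1/3}+R^{-1}(y-x)^2/k;$$
* **(A2)** *$\|\mathcal M_k-\mathcal L_k\|_{R^{20}k^{2/3}}\le\delta k^{1/3}$ for all powers of two $k<n$;*
* **(A3)** *$\Xi_n(\mathcal M_n)=\Xi_n(\mathcal L_n)$.*

*Then $\|\mathcal M_n-\mathcal L_n\|_{R^{30}n^{2/3}}\le\delta n^{1/3-c}$.*

The invariance in (L1) and the equality in (A3) need only hold up to an additive error $\delta^2$, since such errors cost at most $\delta^2n^C$ in the proof. Along the way we show that, for $\theta_3,\theta_4,\theta_3',\theta_4'\in[1/8,8]$,
$$\|\mathcal L_1^\theta-\mathcal L_1^{\theta'}\|_{R^{31}}\le R^C|\theta-\theta'|_1.\tag{3.1}$$

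We postpone both proofs and first iterate the theorem. Fix exponents $0<\iota\ll b\ll\kappa\ll1$. A family of kernels $(\mathcal M_t)_{t>0}$ is *tame at scale $t$* if there is a concave function $\mathsf m$ such that the following hold with $R=t^{2\iota}$, for all integers $k\le n\le t^b$ and $s=t/n$.

* **(T1)** W.o.p., $|\mathcal M_{ks}(x,y)-ks\,\mathsf m(\frac{y-x}{ks})|\le(ks)^{1/3+\iota}$ for $|x|\le t$ and $|y-x|\le ks$.
* **(T2)** There is a kernel supported on $|y-x|\le R^3s^{2/3}$ which satisfies (L1) in units of $s^{2/3}$ and agrees there with $\mathcal M_s$. Its $k$-fold product agrees with $\mathcal M_{ks}$ for $|y-x|\le R^2ks^{2/3}$. Agreement and invariance are meant in a suitable coupling, w.o.p. for $|x|\le t$, up to an error $t^{1/4}$.

Define $\theta(t)$ by $\Xi_t(\mathcal L_t^{\theta(t)})=\Xi_t(\mathcal M_t)$, and consider the property
$$\mathsf H(t):\qquad \|\mathcal M_t-\mathcal L_t^{\theta(t)}\|_{t^{2/3+50\iota}}\le t^{1/3-\kappa}.$$

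**Theorem 3.2.** *Let $t$ be large and let $\mathcal M$ be tame at scale $t$. Suppose that $\mathsf H(s)$ holds, with $\theta_3(s),\theta_4(s)\in[1/4,4]$, for $t^{1-b}\le s\le t/2$. Then $|\theta(t)-\theta(t/2)|_t\le Ct^{-\kappa}$, and $\mathsf H(t)$ holds with right side $o(t^{1/3-\kappa})$.*

*Proof.* Take a power of two $n\in[t^b/2,t^b]$, put $s=t/n$, and let $k<n$ be a power of two. Comparing (T1) with $\mathsf H(ks)$ shows that $\mathsf m(u)$ is within $C(ks)^{-2/3+\iota}$ of the parabola of $\mathcal L^{\theta(ks)}$ for $|u|\le R^{20}(ks)^{-1/3}$. By concavity, the optimal midpoints for the values in $\Xi_{2ks}(\mathcal M_{2ks})$ lie w.o.p. in the window of $\mathsf H(ks)$. Replacing the two halves in turn gives
$$|\theta(2ks)-\theta(ks)|_{ks}\le C(ks)^{-\kappa}.\tag{3.2}$$

Normalize so that $\theta(t)=(0,0,1,1)$. By (3.2) and (3.1), (A2) holds in units of $s$ with $\delta=R^Cs^{-\kappa}$. Using the largest admissible $k$ for each $u$, we also get
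$$|\mathsf m(u)+u^2|\le Ct^{-2/3+\iota}+R^{-30}u^2\qquad\text{for }|u|\le R^3s^{-1/3}.$$
With (T1) and (T2) this gives (A1) for slopes up to $R^2$. For larger slopes, (A1) follows by adding the bounds for $k=1$. Finally, (A3) is the definition of $\theta(t)$. Theorem 3.1 now gives the relative error $\delta n^{-c}=R^Ct^{-\kappa}n^{\kappa-c}=o(t^{-\kappa})$. ∎

**Corollary 3.3.** *For large $t$, the family $\log Z(\cdot,0;\cdot,t)$ satisfies $\mathsf H(t)$ with right side $o(t^{1/3-\kappa})$. Its parameters $(\theta_3,\theta_4)$ tend to $(2^{-1/2},2^{1/2})$.*

*Proof.* The families $\mathcal Z^T$ are tame at all large scales, uniformly in $T\ge1$. Indeed, Proposition 2.2(2) gives (T1). It also allows us to replace Chapman–Kolmogorov integrals by maxima with a logarithmic error, and then Lemma 2.3 gives (T2).

Hence Theorem 3.2 applies above a scale $t_*$ which does not depend on $T$. By Proposition 2.2(1)–(2), we can fix $T$ so large that $\mathsf H(s)$ holds for $1\le s\le t_*$. Now iterate. The parameters stay in range because their increments are summable. ∎

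### 3.2. Brownian structure of height profiles

Let $\Lambda\ge R$ and $T\ge1$ be at most polynomial in $n$. A *profile of age $T$* is a function
$$h=\sup_x\big(f(x)+\mathcal L_{T'}(x,\cdot)\big),\qquad T\le T'\le\Lambda T,$$
where $f$ is supported in $[-\Lambda T^{2/3},\Lambda T^{2/3}]$. We only look at $h$ on a bounded multiple of this interval. In the proofs of this subsection we scale so that $T'=1$, which affects only powers of $\Lambda$.

Let $\mathcal A^\pm$ be the ensembles rooted at $x_\pm=\pm2\Lambda$. For the root $x_-$ put $h_j=\sup_x(f(x)+h_j^x)$. Then $h=h_1$, and the $h_j$ satisfy (2.1). By (2.1) and its mirror image,
$$h-\mathcal A^-_1\text{ is nondecreasing},\qquad h-\mathcal A_1^+\text{ is nonincreasing}.\tag{3.3}$$

Put $w=\Lambda^{-5}$. Over unit intervals the lines have increments at most $\Lambda^2$ w.o.p. So by Proposition 2.4(4), at the price of a factor $C_k$, we may treat the top $k$ lines on an interval of length $2w$ as independent Brownian motions, given everything below and to the left. By (3.3), w.o.p. $h$ oscillates by at most $R^{1/10}\ell^{1/2}$ on intervals of length $\ell\le w$, for $\ell$ at least polynomially small.

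**Lemma 3.4.** *Let $h$ be a profile of age $T$, let $g$ be any deterministic function, and let $1\le r\le\Lambda^{-C}T^{1/3}$. W.o.p., in a given interval of length $T^{2/3}$, the points where $h+g$ is within $r$ of its supremum over that interval can be covered by $R$ intervals of length $Rr^2$.*

*Proof.* Divide the interval into cells of length $Rr^2$. Fix $A$. We claim that if $k$ is large, then with probability $1-O(n^{-A})$ we have $h_1-h_{k+1}>Rr$ at all endpoints of cells.

Suppose that this fails at $y$. Let $V(u)$ be the last passage value across the top $k$ lines of $\mathcal A^-$ on $[y,y+u]$. By (2.1) and (3.3),
$$\mathcal A_1^+(y+u)-\mathcal A^+_1(y)\ge V(u)-Rr\qquad\text{for all }u\ge0.$$
There are $N\ge c\log\Lambda$ dyadic scales $u$ between $R^2r^2$ and $w$. Either $V(u)\le\frac12\sqrt{ku}$ on half of them, or the left side exceeds $\frac14\sqrt{ku}$ on half of them.

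For a Brownian motion $B$, the quadratic form $\sum_uB(u)^2/u$ has trace $2N$ and bounded norm. So the second event has probability at most $C2^{-A'N}$, where $A'\to\infty$ with $k$. For the first event, bound $V(u)$ below by the increment of line $k$ on $[y,y+u/2]$ plus the passage value on $[y+u/2,y+u]$. These passage values are independent, and each exceeds $\sqrt{ku}$ with probability tending to one as $k\to\infty$. The same bound follows, and the claim is proved.

Now use Proposition 2.4(4), let $\bar B$ be the average of the top $k$ lines, and condition on everything except $\bar B$. On the event of the claim, the optimal path to a point of cell $i$ enters the top $k$ lines before cell $i-1$. Hence on cell $i$, the profile $h$ equals $\bar B$ plus a function determined by $\bar B$ before cell $i-1$.

The increment of $\bar B$ over cell $i-1$ is Gaussian with standard deviation much larger than $r\log n$. Therefore, for any level $z$, a cell on which $h+g$ reaches $z-r$ exceeds $z+r$ with conditional probability at least $1/2$, up to negligible errors. Apply this separately to even and odd cells. The probability that $R$ cells reach $z-r$ and none exceeds $z+r$ is negligible. A union bound over $z\in r\mathbb Z$ finish the proof. ∎

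For an interval $J$, let $h^J$ be obtained from $h$ by replacing $h|_J$ with an independent Brownian bridge with the same endpoints. Let $\nu_J$ be the law of $h$ minus the law of $h^J$. Define the event
$$\mathsf N_J=\Big\{\sup_{J^c}(h+g)<\min_{\partial J}(h+g)+\Lambda|J|^{1/2}\Big\}.$$

**Proposition 3.5.** *Let $h,g$ be independent profiles of age $T$. For every family of intervals of length $\ell\ge1$ with overlap at most $\Lambda^C$,*
$$\sum_J\int|\nu_J|(dh)\,\mathbb P(\mathsf N_J\mid h)\le\Lambda^C(\ell/T^{2/3})^{1+c}.$$

What matters is that the exponent is strictly larger than one.

*Proof.* After scaling we may assume $\ell\le\Lambda^{-C}$. By lower semicontinuity of total variation, we may assume that $f$ has finite support and generic values. Put $r=\Lambda^2\ell^{1/2}$.

*Step 1: when resampling fails.* Let $E_x$ be the event that $x$ is the unique maximizer of $f+\mathcal L_1(\cdot,y)$ for all $y\in J$. Use the ensemble rooted at $x$, and condition on everything except $\mathcal A_1|_J$. By Proposition 2.4(2), $E_x$ is the intersection of an event fixed by the conditioning with the event that $f(x)+\mathcal A_1$ stays above
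$$\max_{x'}\big(f(x')+\mathcal L_1(x',\cdot)-\Gamma(x\wedge x',x\vee x';\cdot)\big)$$
on $J$. This barrier is fixed by the conditioning, and on $E_x$ so is $h$ outside $J$. By Proposition 2.4(3), the pair $(h,h^J)$ is exchangeable on the event that $E_x$ holds and $h^J$ stays above the barrier.

Thus $\nu_J$ comes only from the event that the maximizer changes in $J$, or that $h$ approaches the barrier within $\sup|h-h^J|$. In both cases there are w.o.p. $y\in J$ and $x_1\le x_2$ with
$$f(x_i)+\mathcal L_1(x_i,y)\ge h(y)-r\quad(i=1,2),\qquad\Gamma(x_1,x_2;y)\le r.\tag{3.4}$$

*Step 2: consequences of (3.4).* Write $J=[y_-,y_+]$. Let $V_+(u)$ be the last passage value across the top two lines of $\mathcal A^-$ on $[y_+,y_++u]$. Define $V_-$ in mirror fashion from $\mathcal A^+$ and $y_-$. Since $\Gamma(x_-,x_2;y)\le r$, (2.1) and its mirror image give
$$h(y_\pm\pm u)-h(y_\pm)\ge V_\pm(u)-Cr.$$
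The events $\mathsf R_\pm=\{\Gamma(x_-,x_+;y_\pm)\le Cr\}$ also hold.

Put $Q(V)=\mathbb P(V+B\le Cr\text{ on }[0,w])$, with $B$ a Brownian motion and $V$ fixed. Given $h$, the probability of $\mathsf N_J$ is then at most $CQ(V_+)Q(V_-)$. To see this, condition on the left-rooted ensemble of $g$ except for its top line on $(y_+,y_++1)$. This fixes $g$ to the left of $y_+$. By (3.3) and Proposition 2.4(3), the increments of $g$ to the right of $y_+$ stochastically dominate those of a free bridge. This gives the factor $CQ(V_+)$, and the right-rooted ensemble then gives $CQ(V_-)$.

By the Cauchy–Schwarz inequality, it remains to bound $\sum_J\mathbb E[\mathbf 1_{\mathsf R_+}Q(V_+)^2]$ and its mirror image.

*Step 3: counting.* Treat the top two lines of $\mathcal A^-$ as Brownian motions on an interval of length $2w$. The event $\mathsf R_+$ is determined by the past of $y_+$, so it is independent of $V_+$. The function $\mathcal A^+_1-\mathcal A^-_1$ is nondecreasing, and w.o.p. it increases by at most $\Lambda^C$ in total. After each occurrence of $\mathsf R_+$, by (2.1), it increases by $r$ within distance $r^2$ with probability at least $c$. Hence the expected number of occurrences before it has increased by $\Lambda^C$ is at most $\Lambda^C\ell^{-1/2}$. It therefore suffices to prove
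$$\mathbb EQ(V_+)^2\le\Lambda^Cr^{3+c}.\tag{3.5}$$

*Step 4: a cone.* The left side of (3.5) is the probability that $V_+$ stays below $Cr$ plus the minimum of two further independent Brownian motions. By Pitman's theorem, this is the probability that a five-dimensional Brownian motion, started at distance $O(r)$ from the vertex, stays for time $w$ in the cone
$$K=\{(z,a,a')\in\mathbb R\times\mathbb R^3\times\mathbb R:\ \sqrt2z>|a|+|a'|\}.$$
This probability is $O((r/\sqrt w)^\gamma)$, where $\gamma$ is the degree of the positive harmonic function of $K$ [DeB]. As in [LS], we bound $\gamma$ by the Faber–Krahn inequality.

For independent standard normals $N_1,N_2,N_3$, the solid angle fraction of $K$ is
$$\mathbb E\big[N_1^2;\ \sqrt2N_3>|N_1|+|N_2|\big]=\frac16-\frac1{2\sqrt3\,\pi}<0.075,$$
by Gaussian integration by parts in $N_1$. The polynomial $z(7z^2-3|X|^2)$ is harmonic in $X=(z,a,a')\in\mathbb R^5$. It is the positive harmonic function of the circular cone $z>\sqrt{3/7}\,|X|$, whose fraction is $\frac12-\frac9{14}\sqrt{3/7}>0.079$. The Faber–Krahn inequality on the sphere gives $\gamma>3$, which proves (3.5). ∎

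### 3.3. Replacing one factor

Call $g$ *regular* if $|g(y)-g(y')|\le R^2(1+|y-y'|)$. For local kernels, define $d(\mathcal K,\mathcal K')$ like $\|\mathcal K-\mathcal K'\|$, but using only data supported in an interval of length $R^{20}$ on which one of them is finite and regular. Recall that
$$\mathbb EF(X)-\mathbb EF(X')=-\int F'(r)\big(\mathbb P(X\le r)-\mathbb P(X'\le r)\big)\,dr.\tag{3.6}$$
Divide $\mathbb R$ into *blocks* of length $R^4$.

**Lemma 3.6.** *Let $d(\mathcal K,\mathcal K')\le\delta$. Let $f$ be supported in an interval of polynomial length on which $g$ is regular. Let $N$ be the number of blocks on which $f+g$ comes within $R^6$ of its supremum. Then*
$$|\mathbb EF(\langle f,\mathcal K,g\rangle)-\mathbb EF(\langle f,\mathcal K',g\rangle)|\le R^C\delta N.$$

*Proof.* Let $X_i(r)$ indicate that $f(x)+\mathcal K(x,y)+g(y)>r$ for some $x$ in block $i$ and some $y$. These variables are 1-dependent, and we must compare $\mathbb E\prod(1-X_i)$ for the two kernels. Only $r\ge\sup(f+g)-R$ matters, and then only the $N$ blocks of the statement can have $X_i=1$.

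First consider levels at which $\sum\mathbb EX_i>R$ for one of the kernels. Either both sums exceed $R/2$, and both products have negligible expectation, or the two sums differ by at least $R/2$. The latter levels have Lebesgue measure at most $\delta N$.

For the remaining levels we can select, independently of $r$, non-adjacent blocks spaced at most $CR^2$ blocks apart, with $\mathbb EX_i\le1/R$ for both kernels. Expand the factors $1-X_i$ of the selected blocks. The expectation factorizes at each selected block where the term $1$ is chosen. This gives a sum, over partitions into intervals $I$, of products of weights $w_I$. Here $\pm w_I$ is the probability that $X_i=1$ exactly on the selected blocks inside $I$.

Telescoping from left to right bounds the difference by $\sum_I|w_I-w'_I|$, because the remaining factors sum to probabilities. If $I$ contains $j$ selected blocks, then $|w_I|,|w'_I|\le R^{-j}$, so only $j\le\log R$ matters. For these $I$, inclusion–exclusion gives $\int|w_I-w_I'|\,dr\le2^j\delta$. Finally, $w_I=w'_I$ unless $I$ contains one of the $N$ blocks. ∎

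**Proposition 3.7.** *Let $d(\mathcal K,\mathcal K')\le\delta$, and let $h,g$ be independent profiles of age $T\ge\Lambda^C$. Then*
$$\mathbb EF(\langle h,\mathcal K,g\rangle)-\mathbb EF(\langle h,\mathcal K',g\rangle)=\sum_{j=1}^4c_j\mathcal O_j+O\big(\delta\Lambda^CT^{-2/3-c}+\delta^2T^C\big).$$
*The numbers $c_j$ depend only on $\mathcal K$ and $\mathcal K'$. The numbers $\mathcal O_j$ do not depend on $\mathcal K$.*

*Proof.* *Step 1: cycles.* Put $\rho=R^5$. For a level $r$, set $S=h+g-r$ and $U=h-g$. Reading from left to right, a *cycle* starts when $S$ hits $-\rho$ and ends when $S$ next leaves $(-2\rho,\rho)$. Let $\pi_i$ be the probability over $\mathcal K$ that $h(x)+\mathcal K(x,y)+g(y)\le r$ for all $x,y$ in cycle $i$, and define $\pi_i'$ likewise from $\mathcal K'$.

Both are fixed functionals of the increments of $(h,g)$ during the cycle, and both vanish if the cycle ends at the top. W.o.p. the profiles oscillate by at most $R^3$ over distances $10R^4$, and cycles which end at the bottom have length at most $R^{11}$. So every pair that can violate the constraint lies deep inside a cycle, and
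$$\mathbb P(\langle h,\mathcal K,g\rangle\le r\mid h,g)=\prod_i\pi_i.$$

For a functional $w$ of a cycle which vanishes on top exits, set
$$\mathrm L(w)=-\mathbb E\int F'(r)\sum_iw_i\prod_{j<i}\pi_j\prod_{j>i}\pi'_j\,dr.$$
By (3.6), the quantity to be computed is $\mathrm L(\pi-\pi')$.

Say that $w$ has *size* $\delta$ if, on paths with the above oscillation bounds, $\int\sum|w_i|\,dr\le\delta R^C$, where the sum is over cycles starting in an interval of length $R^{12}$. The functional $\pi-\pi'$ has size $\delta$. Indeed, each of its values is the difference of the two probabilities for the data restricted to one of $R^C$ intervals with integer endpoints.

Let $\mathbf E$ denote expectation for a cycle of two Brownian motions. Averaging the size bound over Brownian paths and over $r\in[\rho,2\rho]$ gives $\mathbf E|w|\le\delta R^C$. Let $\Delta x$ be the length of the cycle and $\Delta U$ the increment of $U$ during it. The *moments* of $w$ are
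$$\mathbf E[w],\qquad\mathbf E[w\,\Delta U],\qquad\mathbf E[w\,(\Delta U)^2],\qquad\mathbf E[w\,\Delta x],$$
of orders $0,1,2,2$. We claim that if $w$ has size $\delta$ and its moments of order less than $o\in\{2,3\}$ vanish, then
$$|\mathrm L(w)|\le\delta\Lambda^C\big(T^{-o/3}+T^{-2/3-c}\big).\tag{3.7}$$

*Step 2: one scale.* Let $B$ be a dyadic interval of length $\ell\ge R^{12}$, and let $J$ be the concentric interval of length $R^2\ell$. Let $\Phi_B$ be the contribution to $\mathrm L(w)$ of the cycles starting in $B$, after $h|_J$ and $g|_J$ have been averaged as Brownian bridges. We show that, for typical endpoint values,
$$|\Phi_B|\le\delta R^C\ell^{-o/2}\,\mathbf 1_{\mathsf N_J}.\tag{3.8}$$

Nonzero weight requires $S\le\rho$ everywhere and $S=-\rho$ somewhere in $B$. This gives the indicator, and restricts $r$ to an interval of length $R^C\ell^{1/2}$. It also shows that at most $R$ cycles in $B$ matter, since each ends at the top with probability at least $c$.

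Fix one of these cycles and use the Markov property at its start, first for free Brownian motions. Run the marked cycle. Then continue, with the weights $\pi'$, until $S$ hits $-\sqrt\ell$. Then continue until $S$ has moved by $\sqrt\ell/2$. For each of the two possible final values of $S$, the signed law of the total increment of $(x,U)$ is a convolution $\mu_w*\mu'*\mu''$ of three stages.

By gambler's ruin, $\mu'$ has mass at most $C\rho\ell^{-1/2}$. By Brownian scaling, $\mu''$ has a smooth density with $\|\partial_x^i\partial_U^j\mu''\|_1\le C\ell^{-i-j/2}$. Taylor's formula and the vanishing moments give $\|\mu_w*\mu''\|\le\delta R^C\ell^{-o/2}$. So the signed law has total variation at most $\delta R^C\ell^{-(1+o)/2}$.

The remaining weights, and the density of the bridge with respect to free motion, enter through a function of the final state only. W.o.p. the three stages last at most $R^{1/10}\ell$, and then this function is bounded by $C$. Integrating over $r$ proves (3.8).

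*Step 3: all scales.* If $B'$ is the parent of $B_1$ and $B_2$, then $\Phi_{B'}$ is the bridge average of $\Phi_{B_1}+\Phi_{B_2}$. Apply Proposition 3.5 to $h$ and then to $g$. Passing from scale $\ell$ to $2\ell$ changes $\sum_B\mathbb E\Phi_B$ by at most
$$\delta\Lambda^C\ell^{-o/2}(\ell/T^{2/3})^{1+c}.$$
The first averaging obeys the same bound, by the definition of size. At $\ell=\Lambda^{-C}T^{2/3}$ there are only $\Lambda^C$ intervals, and we use (3.8) directly. Summing over scales gives (3.7).

*Step 4.* The functions $1,\Delta U,(\Delta U)^2,\Delta x$ are linearly independent. So there are fixed functionals $w^1,\dots,w^4$, bounded by $R^C$, whose moment vectors are the four unit vectors. Let $c_j$ be the moments of $\pi-\pi'$, so that $|c_j|\le\delta R^C$. Apply (3.7) with $o=3$ to $\pi-\pi'-\sum c_jw^j$. Finally, define $\mathcal O_j$ as $\mathrm L(w^j)$ with $\pi$ replaced by $\pi'$. By the size bound for $\pi-\pi'$, this changes $\mathrm L(w^j)$ by at most $\delta T^C$. ∎

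*Proof of (3.1).* The claim is immediate for $\theta_1,\theta_2,\theta_3$. For $\theta_4$, by scaling, it suffices to show that
$$\|\mathcal L_{2T+1}-\mathcal L_{2T}\|_{R^{32}T^{2/3}}\le R^CT^{-2/3}\qquad\text{for }R^C\le T\le n^A.$$
Let $\mathcal K$ be the local version of $\mathcal L_1$ given by Lemma 2.3. Let $\mathcal K'$ equal a constant $a$ on the diagonal and $-\infty$ elsewhere. By continuity we can choose $|a|\le R$ so that $\mathbf E[\pi-\pi']=0$. The moment of order one vanishes by the symmetry exchanging $h$ and $g$.

By (3.7) with $o=2$, the kernels $\mathcal L_{2T+1}$ and $\mathcal L_{2T}+a$ are within $R^CT^{-2/3}$ of each other. Comparing the means of their values at $(0,0)$ gives $|a|\le R^CT^{-2/3}$. ∎

### 3.4. Proof of Theorem 3.1

Choose $\iota_0\ll\eta'\ll\eta\ll1$ and powers of two
$$k_1\asymp n^{1-10\eta},\qquad k_2\asymp n^{1-\eta},\qquad k_3\asymp n^{1-\eta'}.$$
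A *word* is a product of boundedly many factors $\mathcal M_k$ and $\mathcal L_k$. Put $W=R^{30}n^{2/3}$. All data are supported within $O(W)$ of the origin.

*Step 1: geometry.* Words satisfy (A1) up to a constant factor. So an optimal path with slope $u$ over a stretch of length $k$ stays within $C(R^{1/2}k^{2/3}+R^{-1/2}|u|k)$ of its chord. By repeated halving, a path with overall slope $u_0$ has slope at most $2|u_0|+CR^{1/2}k^{-1/3}$ over every stretch of length $k$.

It follows that optimal paths stay within $O(W)$ of the origin. Also, a word of length at least $Wk^{1/3}$ turns any data into a function which is regular in units of $k$, that is, with space unit $k^{2/3}$ and height unit $k^{1/3}$. To see this, modify the last $k$ steps of an optimal path.

Next to such a function, a factor $\mathcal M_k$ or $\mathcal L_k$ may w.o.p. be replaced by a kernel which is local in units of $k$. For $\mathcal M_k$ we restrict the paths and truncate, and for $\mathcal L_k$ we use Lemma 2.3. By (A2), these two local kernels satisfy $d\le C\delta$.

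Applying Lemma 3.6 with $k=1$ to one factor after another gives a crude bound. For every word $\mathcal N$ of length $k\ge k_3$,
$$\|\mathcal N-\mathcal L_k\|_{O(W)}\le\delta n^C.\tag{3.9}$$

*Step 2: a sharper bound for one replacement.* Let $h,g$ be the functions on the two sides of a factor $\mathcal M_k$ in a word, and put $r=R^6k^{1/3}$. The indicator that a block $B$ is counted in Lemma 3.6 is at most
$$r^{-1}\big[\sup(h+g+2r\mathbf 1_B)-\sup(h+g)\big].\tag{3.10}$$
By (3.9), in the expectation of (3.10) we may replace the longer side of the word by the landscape, at cost $\delta n^C$. Lemma 3.4 then bounds the sum over $B$ by $R^C$. Hence replacing one factor $\mathcal M_k$ by $\mathcal L_k$, for a power of two $k\le k_3$, costs at most
$$\delta R^Ck^{1/3}.\tag{3.11}$$

*Step 3: the sweep.* First replace the initial and final $k_3$ steps by the landscape. Then sweep from left to right. When the current word is $\mathcal L_i\mathcal M_{k_2}\mathcal M_{k_1}\mathcal N$, replace $\mathcal M_{k_1}$ by $\mathcal L_{k_1}$, and then $\mathcal M_{k_2}$ by $\mathcal L_{k_2}$. The last incomplete stretch is replaced in at most $\log_2n$ dyadic pieces.

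By (3.11), all replacements except those of the factors $\mathcal M_{k_2}$ cost at most $\delta n^{1/3-c}$ in total. It remains to study
$$\mathbb EF(\langle f,\mathcal L_i\mathcal M_{k_2}\mathcal L_{k_1}\mathcal N,f'\rangle)-\mathbb EF(\langle f,\mathcal L_{i+k_2+k_1}\mathcal N,f'\rangle).\tag{3.12}$$

*Step 4: $\mathcal N$ may be replaced by the landscape in (3.12).* Write (3.12) as a sum of $k_2$ terms, replacing the unit factors of $\mathcal M_{k_2}$ from right to left. In each term, a unit factor lies between a regular function $h$ and a function $g$. Given $\mathcal N$, the function $g$ is a profile of age $k_1$, with $\Lambda=R^Cn/k_1$.

Call a block *live* at level $r$ if it contains $x$ with $h(x)+g(y)\ge r-R$ for some $|y-x|\le R^3$. The probability in (3.6) factorizes over maximal runs $I$ of live blocks. Telescope over these runs. Terms with $\sup(h+g)>r+R$ vanish, so by Lemma 3.4 only runs of length at most $R^{15}$ matter.

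Let $J_0$ and $J$ be obtained by enlarging $I$ by two and three blocks on each side. The factors belonging to the other runs give the probability that $a+g\le r$ everywhere. Here $a$ is a random function built from $h$ and the rows of the kernels outside $I$, and it is independent of $g$. So the term of $I$ is an average over $a$ of
$$\int F'(r)\,w\big((g-r)|_{J_0}\big)\,\mathbf 1\{a+g\le r\text{ off }J_0\}\,dr,\qquad\text{where }\int|w(g-r)|\,dr\le C\delta.\tag{3.13}$$
We include in $w$ the condition that $g$ is regular on $J_0$. The average vanishes off $\mathsf N_J$.

Replace $g$ by $g^J$. To estimate the error, use (3.9) as in (3.10) to replace $h$ by a profile in $\mathbb P(\mathsf N_J\mid g)$, and apply Proposition 3.5. Summed over $I$, the error is at most $\delta\Lambda^Ck_1^{-2/3-c}+\delta^2n^C$.

Write $J=[y_-,y_+]$. After averaging the bridge, (3.13) becomes
$$\int F'(r)\,\Psi\big(g(y_-)-r,\,g(y_+)-r\big)\,\mathbf 1\{a+g\le r\text{ off }J\}\,dr,$$
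where
$$\Psi(z_-,z_+)=\iint\bar w(u_-,u_+)\,\varphi(u_-,u_+\mid z_-,z_+)\,q_-(z_-,u_-)\,q_+(z_+,u_+)\,du_-\,du_+.$$
Here $\varphi$ is the Gaussian density of the values of the bridge at $\partial J_0$, and $\bar w$ is the conditional mean of $w$. The functions $q_\pm$ are the probabilities of respecting the constraint on the two components of $J\setminus J_0$.

We have $\iint|\bar w|\le\delta R^C$. Moreover, $q_\pm$ is decreasing in $z_\pm$, and $\varphi$ is a Gaussian function of $(z_-,z_+)$. Hence $\Psi$ is a superposition of indicators $\mathbf 1\{z_-\le z'_-,\,z_+\le z'_+\}$ against a signed measure of total variation at most $\delta R^C$.

Each such indicator, multiplied by $\mathbf 1\{a+g\le r\text{ off }J\}$, has the form $\mathbf 1\{\sup(a'+g)\le r\}$. By (3.9), replacing $\mathcal N$ by the landscape therefore changes the term by at most $\delta^2n^C$.

There are at most $n$ unit factors in the whole sweep. The total error of this step is thus
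$$n\big(\delta\Lambda^Ck_1^{-2/3-c}+\delta^2n^C\big)\le\delta n^{1/3-c'},$$
if $\eta$ is small and $C_0$ is large.

*Step 5: four parameters.* Now Proposition 3.7 applies to (3.12) in units of $k_2$, with $T=k_3/k_2$ and $\Lambda=R^Cn/k_3$. The coefficients $c_j$ are the same at every stage of the sweep. The errors add up to at most
$$\delta\Lambda^Cn^{1/3}(k_2/n)^c+\delta^2n^C.$$
We have proved the following, using only (A1) and (A2). There is a linear space $\mathcal V$ of functions of $(f,f',F)$, of dimension at most four and independent of $\mathcal M$, such that
$$(f,f',F)\longmapsto\mathbb EF(\langle f,\mathcal M_n,f'\rangle)-\mathbb EF(\langle f,\mathcal L_n,f'\rangle)\tag{3.14}$$
is uniformly within $\delta n^{1/3-c}$ of $\mathcal V$.

Apply this to the four landscapes obtained by changing one coordinate of $\theta=(0,0,1,1)$ by $\delta$ in the norm $|\cdot|_n$. By (3.1), they satisfy (A2) with $\delta R^C$ in place of $\delta$. We obtain four elements of $\mathcal V$ of supremum norm at most $\delta R^Cn^{1/3}$.

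Evaluate these elements on the four observables defining $\Xi_n$, with the absolute deviation centered at $\mathbb E\mathcal L_n(0,0)$. Up to $o(1)$, the resulting matrix is $\delta n^{1/3}$ times a fixed invertible matrix. So the four elements form a basis of $\mathcal V$, and every element of $\mathcal V$ is bounded by $R^C$ times its largest value on the four observables. By (A3), the function (3.14) vanishes on them. Hence it is at most $\delta R^Cn^{1/3-c}$, and the theorem follows by taking $\iota_0$ small. ∎

## 4. Approximation by the stochastic heat equation

Let $\mu$ be the degree on $\mathcal C$, extended by zero. Put $\bar\mu=\mathbb E\mu(0)$ and $m=e^\lambda-1$. Define
$$G(x,y)=(m\mu-\Delta_\omega)^{-1}([x],[y])=\sum_{j\ge0}e^{-\lambda(j+1)}\frac{P^x_\omega(X_j=[y])}{\mu([y])}.$$
This function is symmetric, $c\le G(y,y)\le1/m$, and
$$e^{-a_\lambda(x,y)}=\frac{G(x,y)}{G(y,y)},\qquad G(x,y)\ge\frac{G(x,w)G(w,y)}{G(w,w)}.\tag{4.1}$$
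The paths which visit $x=z_0,z_1,\dots,z_k=y$ in this order contribute at most $C^k\prod G(z_{i-1},z_i)$ to $G(x,y)$. Put
$$\epsilon=(m\bar\mu/\mathsf a)^{1/2},\qquad\bar G(z)=\frac{K_0(\epsilon|z|)}{2\pi\mathsf a},$$
where $K_0$ is the modified Bessel function.

Fix a direction $v$. For an edge $e$, superscripts $0$ and $1$ refer to the configurations with $e$ closed and open. Let $N_e$ be the number of edges of $\mathcal C^1$ which are not in $\mathcal C^0$. Set
$$D_e=\nabla_e\psi^0\,\nabla_e\psi^1\,\mathbf 1\{\text{both endpoints of }e\text{ lie in }\mathcal C^0\}-\frac{2\mathsf a}{\bar\mu}N_e.$$
Order the edges lexicographically, let $\mathcal F_{<e}$ be generated by the edges before $e$, and put
$$q=p(1-p)\sum_e\mathbb E\big[\mathbb E[D_e\mid\mathcal F_{<e}]^2\big],\qquad\nu=\frac1{\epsilon v_1^3},\qquad\beta=\frac{\epsilon\sqrt q}{2\mathsf av_1}.$$
The sum is over one horizontal and one vertical edge. Lemma 4.5 shows that $q>0$. The rescaled coordinates are
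$$\mathbf P(x,t)=t\,\frac{\nu}{\beta^4}\,\frac v{v_1}+x\,\frac\nu{\beta^2}\,e_2.$$
Their units have order $\epsilon^{-5}$ in time and $\epsilon^{-3}$ in space.

**Theorem 4.1.** *There is $\gamma>0$ such that the following holds uniformly in $v$ as $\epsilon\to0$. There are a linear function $\ell$ with $\ell(v)\sim\epsilon$ and a coupling with $Z$ such that w.o.p.*
$$\log G\big(\mathbf P(x,s),\mathbf P(y,t)\big)=-\ell\big(\mathbf P(y-x,t-s)\big)+\log Z(x,s;y,t)+O(\log\epsilon^{-1})$$
*for $|x|,|s|\le\epsilon^{-1}$, $1\le t-s\le\epsilon^{-\gamma}$ and $|y-x|\le t-s$. Moreover, w.o.p. $|\log G(0,rv)+r\ell(v)|\le\epsilon^{-o(1)}$ for $0\le r\le C\epsilon^{-5}$.*

### 4.1. Deterministic estimates

Write $L$ for any fixed power of $\log\epsilon^{-1}$. Call $\omega$ *good* if the following hold in $B(0,\epsilon^{-20})$: all $\mathcal X_z\le L$, and the averages of $\mu$ and $\mathbf 1_{\mathcal C}$ over squares of side $\epsilon^{-1/4}$ are within $\epsilon^{1/8}$ of their means. This holds w.o.p., by Proposition 2.1(1) and Hoeffding's inequality. In this subsection $\omega$ is good and all points lie in $B(0,\epsilon^{-7})$.

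For $z',z''\in\mathcal C$ within distance $L$ of $z$ and $r\ge\epsilon^{-c}$,
$$|u(z')-u(z'')|\le L\Big(r^{-1}\|u\|_{z,r}+r\sup_{B(z,r)}|\Delta_\omega u|\Big).\tag{4.2}$$
To prove this, compare $u$ with its harmonic extensions in the balls of radii $r_j=2^{-j}r$. By Proposition 2.1(3), mean exit times are $O(r_j^2)$, so successive extensions differ by at most $Cr_j^2\sup|\Delta_\omega u|$. Apply Proposition 2.1(2) to these differences and sum over $j$.

Since $1\le\mu\le4$ on $\mathcal C$, Proposition 2.1(3) also gives $c\le G(w,w')\le L$ for $|w-w'|\le1/\epsilon$. By (4.1), this is a Harnack inequality with constant $L$. Then (4.2) gives
$$|\log G(x,w)-\log G(x,w')|\le L\epsilon\qquad\text{for }|w-w'|\le2,\ |w-x|\ge1/(2\epsilon).\tag{4.3}$$

**Lemma 4.2.** *There is $c_0>0$ such that for $|x-y|\ge1/\epsilon$,*
$$|\log G(x,y)-\log\bar G(y-x)|\le\epsilon^{c_0}\cdot\epsilon|x-y|.$$

*Proof.* Let $\sigma>0$ be small, and put $l=\epsilon^{-1+2\sigma}$ and $M=\mathsf a/(\bar\mu l^2)$. Consider the Markov operators
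$$K=(M\mu-\Delta_\omega)^{-1}M\mu,\qquad\bar K=(1-l^2\Delta)^{-1}.$$
Let $|f|\le1$ be $l^{-1}$-Lipschitz, and put $u=Kf$ and $M'=M\bar\mu/\varrho$. Then
$$u=(M'-\Delta_\omega)^{-1}\big[M\mu f+(M'-M\mu)u\big].$$

By Proposition 2.1(3), the kernel of $(M'-\Delta_\omega)^{-1}$ is within $\epsilon^c/M$, in $\ell^1(\mathcal C)$, of the corresponding Gaussian integral over $t\ge l$. (The region not covered by that estimate is controlled by comparing total masses.) So $u$ is within $\epsilon^c$ of a $C/l$-Lipschitz function. Substitute this function for $u$ on the right, and average $\mu$ and $\mathbf 1_{\mathcal C}$ over squares. The second term drops out, and $|Kf-\bar Kf|\le\epsilon^c$, with $c$ independent of $\sigma$.

By the Carne–Varopoulos bound, $K$ has exponential tails on scale $l$, up to a polynomial factor. Hence $Kf=(1+O(\epsilon^c))\bar Kf$ whenever $\log f$ is $\epsilon^{1-\sigma}$-Lipschitz. This class of functions is preserved by $\bar K$. Now use
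$$G\mu=M^{-1}\sum_{j\ge1}(1-m/M)^{j-1}K^j$$
with $f=\exp(-\epsilon^{1-\sigma}|\cdot-y|)$. Paths which leave the good ball contribute at most $\exp(-\epsilon^{-17})$. Therefore $G\mu f$ lies between its continuum analogues with $m$ replaced by $m(1\pm\epsilon^{c-5\sigma})$, up to a factor $1+O(\epsilon^c)$. Finally, (4.3) removes the averaging against $f$. ∎

Put $r_0=\epsilon^{-1-c_0/2}$ and $\phi=\epsilon^{c_0/8}$. A pair $(x,y)$ is *aligned* if $y_1-x_1\ge r_0$ and the angle between $y-x$ and $v$ is at most $L\phi$. The power in $L$ may be any fixed number, and the exponents $c$ below do not depend on it. A point $w$ is *central* for the pair if $w-x$ and $y-w$ make angles at most $\phi\log^2\epsilon^{-1}$ with $y-x$.

**Lemma 4.3.** *Let $(x,y)$ be aligned, with $y_1-x_1\ge6r_0$.*

1. *If $w$ is not central and is at distance at least $r_0$ from $x$ and $y$, then $G(x,w)G(w,y)/G(x,y)$ is negligible.*
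2. *For $|z-y|\le1/\epsilon$, we have $G(x,z)=(1+O(\epsilon^c))\,Ye^{-\epsilon v\cdot(z-y)}$, where $Y$ depends only on the edges to the left of $y_1-r_0$. The analogous statement holds at $x$, and $r_0$ may be replaced by any fixed multiple of it.*
3. *If $x_1+3r_0\le w_1\le y_1-3r_0$, then*
$$G(x,y)=(1+O(\epsilon^c))\,2\mathsf a\epsilon v_1\int_{w\text{ central}}G(x,w)G(w,y)\,dw_2.$$

*Proof.* By Lemma 4.2 and (4.1), all but a negligible fraction of $G(x,y)$ comes from paths on which every ordered triple satisfies
$$|w-w'|+|w'-w''|\le(1+3\epsilon^{c_0})|w-w''|+\phi^2r_0.$$
On such a path, extend a chord of length at least $r_0/2$ forwards or backwards until its length doubles or an endpoint is reached. Its direction changes by $O(\phi)$. After $O(\log\epsilon^{-1})$ steps the chord is $(x,y)$. So every such chord is within angle $C\phi\log\epsilon^{-1}$ of $y-x$. This proves (1).

For (2), stop the walk on the vertical line at $y_1-r_0$, and write $G(x,z)=\sum_{x'}\varpi(x')G(x',z)$. Only aligned pairs $(x',y)$ matter. For them, Lemma 4.2 gives $G(x',z)=(1+O(\epsilon^c))\bar G(y-x')e^{-\epsilon v\cdot(z-y)}$.

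For (3), stop the walks from $x$ and from $y$ at distance $r_0$ on either side of the line of integration. Both sides of (3) become mixtures, with the same weights, over pairs $(x',y')$. Non-aligned pairs contribute negligibly on the left, and hence also on the right by (4.1). For aligned pairs, replace $G$ by $\bar G$ and use Laplace's method. ∎

Let $\partial_e$ denote the value with $e$ open minus the value with $e$ closed. We identify an edge with its first endpoint.

**Lemma 4.4.** *Let $(x,y)$ be aligned and $x_1+6r_0\le e_1\le y_1-6r_0$. If $e$ is not central, then $\partial_eG(x,y)/G(x,y)$ is negligible. If $e$ is central, then*
$$\partial_eG(x,y)=\epsilon^2G(x,e)G(e,y)\big(D_e+O(\epsilon^c)\big).$$
*Moreover, $|D_e|\le L$, and up to an error $O(\epsilon^c)$ the variable $D_e$ is determined by the edges within distance $\epsilon^{-1/8}$ of $e$.*

*Proof.* The first claim follows from Lemma 4.3(1). Let $e=\{z,z'\}$, $u=G^0(x,\cdot)$ and $u'=G^1(\cdot,y)$, both extended by zero off their clusters. The resolvent identity reads
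$$\partial_eG(x,y)=-\nabla_eu\,\nabla_eu'-m\big(u(z)u'(z)+u(z')u'(z')\big).$$

Suppose that $z,z'\in\mathcal C^0$. Apply (4.2) to $u/Y-1+\epsilon(\psi^0-\psi^0(z))$ on a ball of radius $\epsilon^{-1+c/2}$, using Lemma 4.3(2) and Proposition 2.1(2). This gives $\nabla_eu=-\epsilon u(z)(\nabla_e\psi^0+O(\epsilon^c))$. Likewise, $\nabla_eu'=\epsilon u'(z)(\nabla_e\psi^1+O(\epsilon^c))$. Since $m=\epsilon^2\mathsf a/\bar\mu$ and $N_e=1$, the formula follows.

Suppose that only $z$ lies in $\mathcal C^0$. Sum the equation for $u'$ over the finite cluster of $z'$. This gives $\partial_eG(x,y)=-2mN_e\,u(z)u'(z)(1+O(\epsilon^c))$. If neither endpoint lies in $\mathcal C^0$, both $\partial_eG$ and $D_e$ vanish.

The bound $|D_e|\le L$ follows from (4.2) applied to $\psi$. The locality follows from (4.2) applied to the difference of the functions $\psi$ for two good configurations which agree near $e$. ∎

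**Lemma 4.5.** *The constant $q$ is bounded above and below, uniformly in $v$.*

*Proof.* It is a polynomial in $v$, so it suffices to show $q>0$. Take $y=-x=10r_0v$ in Lemma 4.4 and let $\epsilon\to0$. The identity $\partial_e\partial_{e'}G=\partial_{e'}\partial_eG$ gives $\partial_{e'}D_e=\partial_eD_{e'}$. Hence, for a finite set $S$ of edges,
$$\mathbb E\Big[D_e\prod_{e'\in S\setminus e}(\omega_{e'}-p)\Big]$$
does not depend on the choice of $e\in S$. If $q=0$, choosing the last edge of $S$ shows that all these coefficients vanish, so $D_e=0$ almost surely. But $D_e=-2\mathsf a/\bar\mu$ when one endpoint of $e$ lies in $\mathcal C^0$ and the other is isolated. This has positive probability because $p<1$. ∎

### 4.2. Proof of Theorem 4.1

Fix $\gamma$ much smaller than the exponents $c$ above, and put $\tau=\epsilon^\gamma$. We argue by induction on a length $r_*\le\tau\epsilon^{-5}$. The hypothesis is that, for $r_0\le|z|\le4r_*$, the variable $G(0,z)$ is w.o.p. within a factor 2 of a deterministic number. Lemma 4.2 gives this for $r_*=100r_0$.

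Let $\hat G(z)$ be the mean of $G(0,z)$ truncated to that range, and put
$$W(x,y)=\min\big(G(x,y)/\hat G(y-x),\,5\big).$$
By (4.3), $\mathbb EW=1+O(\epsilon^c)$. In the steps below, $c$ does not depend on $\gamma$.

*Step 1: the shape of $\hat G$.* For $z=(r,rv_2/v_1+y)$, put
$$g_r(y)=2\mathsf a\epsilon v_1\,\hat G(z)\,e^{\epsilon v\cdot z}\,\mathbf 1\{|y|\le r\}.$$
By Lemma 4.3(2), the two factors in Lemma 4.3(3) are independent up to relative errors $O(\epsilon^c)$. So
$$g_{r+r'}(y)=(1+O(\epsilon^c))\,g_r*g_{r'}(y)\qquad\text{for }|y|\le L\phi(r+r').\tag{4.4}$$
For $|k|\le L\phi$, let $\Theta_r(k)=\log\int g_r(y)e^{\epsilon ky}dy$. By Lemma 4.2, non-aligned $y$ contribute negligibly, so $\Theta_{r+r'}=\Theta_r+\Theta_{r'}+O(\epsilon^c)$. For $r\asymp r_0$, a Bessel integral gives
$$\Theta_r(k)=\epsilon r\Big(v_1-kv_2/v_1-\sqrt{1-(v_2+k)^2}\Big)+O(\epsilon^c).$$

Consider the logarithm of the Laplace transform of a positive measure. If its second differences at step $(\epsilon r)^{-1/2}$ are bounded, then its third derivative is $O((\epsilon r)^{3/2})$. Interpolating between this bound and $|\Theta_{2r}-2\Theta_r|\le\epsilon^c$ gives $|\Theta_{2r}''-2\Theta_r''|\le\epsilon^{c/3}\epsilon r$. After $O(\log\epsilon^{-1})$ doublings,
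$$\Theta_r''=(1+O(\epsilon^c))\,\epsilon^2\nu r\qquad\text{for all }r\le r_*.$$
Approximate additivity also gives $\Theta_r=(r/r_*)\Theta_{r_*}+O(\epsilon^c)$. Indeed, the supremum over $r$ of the difference is at most half of itself plus $O(\epsilon^c)$, as one sees by comparing $r$ with $2r$ or with $r_*-r$.

Let $K=\lfloor\epsilon^{-c'}\rfloor$ with $c'$ small. By (4.4), the tilted and normalized density $g_r$ is, up to a factor $1+O(K\epsilon^c)$ and a negligible error, the $K$-fold convolution of the tilted $g_{r/K}$. For standardized summands with bounded density and third moment, the density of the normalized sum is within $CK^{-1/2}$ of the Gaussian density [BG]. The required bound on the density holds for $r\le CKr_0$ by Lemma 4.2, and is reproduced by this estimate. Evaluating at the mean of the tilted law, we obtain for $r_0\le r\le r_*$ and $|y|\le L\phi r$,
$$g_r(y)=(1+O(\epsilon^c))\frac{e^{-rI(y/r)}}{\sqrt{2\pi\nu r}},\qquad I''=\frac{1+O(\epsilon^c)}\nu.\tag{4.5}$$
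Here $I$ is the Legendre transform of $k\mapsto\Theta_{r_*}(k/\epsilon)/r_*$. For $r\le CKr_0$, (4.5) follows directly from Lemma 4.2.

*Step 2: a mild equation.* Let $(x,y)$ be aligned, with $y_1-x_1\le r_*$. Expand $W(x,y)$ into martingale differences along the order of the edges. Edges outside a polynomial box have a negligible effect. By Lemma 4.3(2), the edges outside the range of Lemma 4.4 contribute $O(\epsilon^c)$ altogether.

For the other edges we use Lemma 4.4. Up to errors $O(\epsilon^c)$:

* $W(x,e)$ equals its conditional mean $W^-(x,e)$ given the edges to the left of $e_1-r_0$;
* $W(e,y)$ has mean one and is determined by the edges to the right of $e_1+r_0$;
* $D_e$ equals its conditional mean $D'_e$ given the edges within $\epsilon^{-1/8}$ of $e$.

These three variables are independent. Put $\zeta_e=(\omega_e-p)\mathbb E[D'_e\mid\mathcal F_{<e}]$. Let $b(z)$ be the density at $z_2$, at time $z_1$, of the Brownian bridge from $x$ to $y$ with variance rate $\nu$. By (4.5), $2\mathsf a\epsilon v_1\hat G(z-x)\hat G(y-z)/\hat G(y-x)$ equals $b(z)$ up to a relative error $O(\epsilon^c)$ in $L^2$. Since $\epsilon^2\iint b^2\le C\tau^{1/2}$, Burkholder's inequality gives, in every moment,
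$$W(x,y)=1+\frac{\epsilon}{2\mathsf av_1}\sum_{e\text{ central}}b(e)\,W^-(x,e)\,\zeta_e+O(\epsilon^c).\tag{4.6}$$
In particular, $W=1+O(\tau^{1/4})$ in every moment.

*Step 3: coupling with white noise.* Tile the plane by squares of side $\epsilon^{-1/2}$. By (4.3), the coefficient of $\zeta_e$ in (4.6) may be frozen on each square. Divide each square into subsquares of side $\epsilon^{-1/4}$, and discard the edges within $\epsilon^{-1/8}$ of their boundaries. Both operations cost $O(\epsilon^c)$, by Burkholder's inequality.

The sums of $\zeta_e$ over subsquares are now independent and identically distributed, with variance $q+O(\epsilon^c)$ per unit area. By Skorokhod embedding, the sum over a square can be coupled with $\sqrt q$ times the integral of a white noise $\xi$ over that square, with relative error $O(\epsilon^c)$ in every moment. We do this independently in each square. Then (4.6) becomes
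$$W(x,y)=1+\beta\iint_{z\text{ central}}b(z)\,W^-(x,z)\,\xi(dz)+O(\epsilon^c).$$

Let $\mathcal W$ be the fundamental solution of the stochastic heat equation with variance rate $\nu$ and noise $\beta\xi$, divided by its mean. It satisfies the same equation exactly, with the integral over the whole slab. The additional region contributes $O(\epsilon^c)$. So each moment norm of $W-\mathcal W$ is at most $C\epsilon^c$ plus $C\tau^{1/4}$ times its supremum over a slightly larger class of aligned pairs. After boundedly many iterations it is $O(\epsilon^c)$. By a union bound and Proposition 2.2(3), w.o.p.
$$W=(1+O(\epsilon^c))\,\mathcal W\quad\text{and}\quad|W-1|\le\tau^{1/5}\tag{4.7}$$
for all aligned pairs of horizontal length at most $r_*$.

*Step 4: concatenation.* Cut an aligned pair into $k\le\tau^{-3}$ slabs of equal width $r\le r_*$, and apply Lemma 4.3(3) from left to right. The direction of the remaining piece drifts by at most $L\phi\log k$, so all pairs remain aligned. Insert (4.5) and (4.7).

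Let $y_i$ be the deviations of the $k$ steps from their average. Skeletons with $\sum y_i^2/(\nu r)>k/\tau$ contribute negligibly, because all factors $W$ and $\mathcal W$ lie in $[1/2,2]$. For the other skeletons, replacing $I$ by a parabola costs a factor $1+O(k\epsilon^c/\tau)$. By the Chapman–Kolmogorov equation, with $z=y-x$,
$$G(x,y)=(1+o(1))\,\frac{\exp\big(-\epsilon v\cdot z-z_1I(z_2/z_1-v_2/v_1)\big)}{2\mathsf a\epsilon v_1\sqrt{2\pi\nu z_1}}\,\mathcal W(x,y).\tag{4.8}$$

For $k\le\tau^{-1/8}$, the product of the factors $W$ is $1+o(1)$. Since $v$ is arbitrary, the induction hypothesis extends from $r_*$ to $\tau^{-1/8}r_*/4$. After boundedly many steps we reach $r_*=\tau\epsilon^{-5}$.

Now expand $I$ to second order at $0$ in (4.8). The constant and linear terms define $\ell$. The quadratic term turns $\mathcal W$ into $Z$ in the coordinates $\mathbf P$, up to a polynomial factor. This proves the first assertion. The second follows from (4.8), together with Lemma 4.2 for $r\le Cr_0$. ∎

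## 5. Proofs of the main theorems

For each direction $v$ put $\mathcal M_t(x,y)=\log G(\mathbf P(x,0),\mathbf P(y,t))$. Write $\alpha=\alpha_\lambda$ and
$$\mathcal D(s)=\sup\big\{|\log G(x,y)+\alpha(y-x)|:\ x,y\in B(0,s\epsilon^{-5})\big\}.$$
The large parameter is now $t\ge\epsilon^{-\gamma/2}$. All constants are uniform in $v$ and in small $\epsilon$.

**Proposition 5.1.** *If $\lambda$ is small, then for all $s\ge\epsilon^{-\gamma/100}$ the property $\mathsf H(s)$ holds in every direction, and $\mathcal D(s)\le s^{1/3+\iota}$ w.o.p. as $s\to\infty$. The family $\mathcal M$ is tame at all scales $t\ge\epsilon^{-\gamma/2}$.*

We first finish the proofs of the main results.

*Proof of Theorems 1.2 and 1.3.* Fix a small $\lambda$. By Theorem 3.2, for each integer $t$ the parameters $\theta(2^jt)$ converge as $j\to\infty$. For large $t$, the limit is within $Ct^{-\kappa}$ of $\theta(t)$ in $|\cdot|_t$. Repeating the proof of (3.2) with $t$ equal pieces shows that $\theta(2^jt)-\theta(2^j)\to0$. So the limit $\theta^*$ does not depend on $t$. By (3.1),
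$$\|\mathcal M_t-\mathcal L_t^{\theta^*}\|_{t^{2/3+50\iota}}\le t^{1/3-\kappa/2}\tag{5.1}$$
for large integers $t$, and hence, after rounding, for all large $t$.

Put $\mathsf m(u)=-\alpha(\mathbf P(u,1))$. Comparing (5.1) with the bound on $\mathcal D$ gives
$$\big|\mathsf m(u)-\theta_1^*-\theta_2^*u+(\theta_3^*/\theta_4^*)u^2\big|\le Ct^{-2/3+\iota}\qquad\text{for }|u|\le t^{-1/3+50\iota}.$$
Choosing $t$ according to $u$, the right side is $O(|u|^{2+c})$, uniformly in $v$. A function with such a uniform expansion at every point is $C^2$. Since $\theta_3^*/\theta_4^*>0$, Theorem 1.3 follows.

By (4.1), $a_\lambda=-\log G+O(1)$. Joint distribution functions of $\mathcal M_t(0,\cdot)$ are probabilities of the form $\mathbb P(\langle f,\mathcal M_t,g\rangle\le0)$. So (5.1) and the expansion of $\mathsf m$ give the convergence to the Airy$_2$ process. The mean and the variance converge by (5.1), because the rescaled variable is w.o.p. at most $Ct^\iota$ and $\iota\ll\kappa$.

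Finally, $nv=\mathbf P(0,t)$ with $t=q^2\epsilon^5n/(16\mathsf a^4)$. By Corollary 3.3 and Theorems 4.1 and 3.2, $(\theta_3^*,\theta_4^*)\to(2^{-1/2},2^{1/2})$ as $\lambda\to0$. Hence
$$\chi=\theta_3^*\Big(\frac{\theta_4^*q^2\epsilon^5}{16\mathsf a^4}\Big)^{1/3}\sim\Big(\frac{q^2}{32\mathsf a^4}\Big)^{1/3}\Big(\frac{\bar\mu\lambda}{\mathsf a}\Big)^{5/6}.\qquad∎$$

It remains to prove Proposition 5.1. The *skeleton* of a path at distance $r$ is defined by letting $z_{i+1}$ be the point following the last visit to $B(z_i,r)$. Its points are $r$-separated, and its steps have length at most $r+1$.

**Lemma 5.2.** *Let $\varphi$ be positively homogeneous, with $\epsilon|z|/2\le\varphi(z)\le2\epsilon|z|$. Let $r\le t^C$ and $\log^2t\le E\le c\epsilon r$. Suppose that w.o.p. $|\log G(x,y)+\varphi(y-x)|\le E$ for $x,y\in B(0,10r)$. Then $|\alpha-\varphi|\le CE$ on $B(0,r)$.*

*Proof.* Proposition 1.1 gives $\alpha\le\varphi+CE$. For the converse, call $z$ bad if some $z'\in B(z,r+1)$ violates the assumed upper bound on $G(z,z')$ by more than 1. Killing at rate $\lambda$ allows us to test this using only the edges in a ball of polynomial radius. So badness has polynomial range and negligible probability.

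For independent marks of probability $\pi$, a large connected set containing the origin has density of marks at most $C\sqrt\pi$ [M]. Splitting the lattice into residue classes, we see that only a negligible fraction of the points of any long skeleton are bad. Summing over skeletons gives $\alpha\ge(1-CE/(\epsilon r))\varphi^{**}$, where $\varphi^{**}$ is the convex envelope of $\varphi$.

By Carathéodory's theorem, $\varphi^{**}(z)$ is an infimum of sums of at most three values of $\varphi$, at vectors of total length at most $4|z|$. By (4.1) and the assumption, each such sum is at least $\varphi(z)-CE$. ∎

*Proof of Proposition 5.1.* For $\epsilon^{-\gamma/100}\le s\le\epsilon^{-\gamma}$, the property $\mathsf H(s)$ follows from Theorem 4.1, Corollary 3.3 and (3.1). The bound on $\mathcal D(s)$ follows from Theorem 4.1, Proposition 2.2(2) and Lemma 5.2.

Now assume that $\mathsf H(s)$ and $\mathbb P(\mathcal D(s)>s^{1/3+\iota})\le1/s$ hold for all $s$ from $\epsilon^{-\gamma/100}$ to $t/2$. We prove both statements at scale $t$, along with the w.o.p. bound.

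*Step 1: improving the exponent.* Suppose that $t^c\le s\le t/2$ and that $\mathcal D(s)\le E:=s^{1/3+1.1\iota}$ w.o.p. Put $K=s^\iota$. We show that w.o.p.
$$\mathcal D(CKs)\le(Ks)^{1/3+\iota}.\tag{5.2}$$

Skeletons show that $|\log G(x,y)+\alpha(y-x)|\le CE(1+\epsilon^5|x-y|/s)$ for all pairs in a polynomial ball. Comparing with $\mathsf H(s)$, the function $\mathsf m(u)$ is within $CE/s$ of the parabola of $\mathcal L^{\theta(s)}$ for $|u|\le s^{-1/3+50\iota}$.

Consider a pair in direction $v$ which is $k\le CK$ slabs of duration $s$ apart. Decompose the paths at their first visits to the separating lines. Then $\log G$ equals the maximum of the sums over the slabs, up to $Ck\log t$. By concavity of $\mathsf m$, a step with slope larger than $s^{-1/3+2\iota}$ loses more than $CKE$. So the maximum is attained within $s^{2/3+4\iota}$ of the chord.

Subtract from the kernel its affine part, given by $\theta_1(s)$ and $\theta_2(s)$. Call a slab *exceptional* if the result exceeds $s^{1/3}\log t$ somewhere in this window, or is below $-s^{1/3}\log t$ on the chord. By $\mathsf H(s)$, this has probability at most $Cs^{-\kappa}$. Paths which go farther than $Cs\epsilon^{-5}$ contribute negligibly to one slab, so these events may be taken finitely dependent. Hence w.o.p. at most $\log t$ slabs are exceptional.

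It follows that $\log G$ is within $C(Ks^{1/3}+E)\log t$ of $ks\theta_1(s)$. An incomplete slab adds at most $CE$. This holds in every direction, so Lemma 5.2 gives (5.2).

*Step 2: improving the probability.* We claim that $\mathcal D(s)\le s^{1/3+1.1\iota}$ w.o.p. for $t^{1/5}\le s\le t/2$. If $t\le\epsilon^{-A}$ for a fixed $A$, this follows by applying Step 1 boundedly many times, starting from the initial range.

Let $t>\epsilon^{-A}$, $s\ge t^{1/20}$ and $K=t^{\iota/100}$. Call a ball of radius $s\epsilon^{-5}$ bad if the bound $s^{1/3+\iota}$ fails in it. By Proposition 2.1(1) and the killing, this can w.o.p. be decided within $\epsilon^{-C}$ times that radius. Cover the ball of radius $\epsilon^{-C}Ks$ by such balls with bounded overlap. Each is bad with probability at most $2/s$, so w.o.p. at most $\epsilon^{-C}\log t$ of them are bad.

Use a straight line for the lower bound on $G$ and skeletons for the upper bound. Then w.o.p.
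$$\mathcal D(Ks)\le\epsilon^{-C}\log t\,\big(Ks^{1/3+\iota}+\max\mathcal D(s)\big),$$
where the maximum is over the relevant translates. At $s=t^{1/20}$, the chemical distance gives $\mathcal D(s)\le\epsilon^{-C}s$ w.o.p. Iterating $O(1/\iota)$ times proves the claim if $A$ is large.

Together with Step 1, we obtain w.o.p.
$$\mathcal D(Cs)\le s^{1/3+\iota}\qquad\text{for }t^{1/4}\le s\le t.\tag{5.3}$$

*Step 3: tameness.* Property (T1) follows from (5.3). The comparison between $\mathsf m$ and a parabola in Step 1 now holds in every direction and at every scale $s\in[t^{1/4},t]$.

By convexity of $\alpha$, a detour at rescaled distance $s^{2/3+2\iota}$ from a chord of duration $s$ increases the $\alpha$-length by much more than $\mathcal D(Cs)$. Argue as in Lemma 4.3. All but a negligible fraction of $G$ comes from paths on which every chord of duration $s\ge t^{1/4}$ has slope within $Cs^{-1/3+2\iota}$ of the overall slope. Hence, for slopes as in (T2), $\mathcal M_{ks}$ equals the max-plus product of the truncated kernels of its $k$ slabs, up to $Ck\log t$.

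The same bound shows that the relevant paths in one slab stay in the strip required by (L1), and backtrack by at most $Ct^{1/4}$. Take two configurations which satisfy these estimates and agree on the part of the strip inside the slab. Cut the paths at time distance $t^{1/2}$ from both ends. The middle pieces are common to both configurations, and by (5.3) the end pieces differ by at most $Ct^{1/6+\iota}$.

So the kernel of a slab is w.o.p. within $Ct^{1/6+\iota}$ of its conditional expectation given the edges in that part of the strip. These conditional expectations have the independence required in (T2). They are invariant under lattice translations, hence under all translations up to the permitted error. As $t^b\cdot t^{1/6+\iota}\ll t^{1/4}$, (T2) follows.

Theorem 3.2 now gives $\mathsf H(t)$. The increments of $\theta_3$ and $\theta_4$ sum to $O(\epsilon^c)$, so these parameters remain in $[1/4,4]$. The induction is complete. ∎
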